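\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Om}{\boldsymbol{\Omega}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
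\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Multiplicative actions along binary forms]{Multiple recurrence and convergence for finitely generated multiplicative actions along binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sort the primes into finitely many classes, and count the prime factors from each class in the values of several binary linear forms and one irreducible binary quadratic form. We prove that the joint distribution of these counts is asymptotically invariant, in total variation, under an explicit group of translations. For finitely generated measure preserving actions of $(\N,\times)$ this gives:
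\begin{enumerate}[label=(\roman*)]
\item Mean convergence of multiple ergodic averages along any number of rational functions that factor into linear forms, as conjectured by Frantzikinakis.
\item A necessary and sufficient condition for multiple recurrence along such functions, which settles the finitely generated case of his recurrence conjecture.
\item A solution to a problem of Frantzikinakis and Mountakis, and recurrence of every set of positive measure along a Pythagorean triple.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multiplicative actions along products of linear forms}

A \emph{multiplicative action} on a probability space $(X,\mu)$ is a family $T=(T_r)_{r\in\Q_{>0}}$ of invertible measure preserving maps with $T_{rr'}=T_rT_{r'}$. We put $T_{-r}=T_r$ and $T_rF=F\circ T_r$. Following Bergelson and Richter \cite{BR}, the action is \emph{finitely generated} if $\{T_p:p\text{ prime}\}$ is finite. The basic example is $T_n=S^{\Omega(n)}$, where $\Omega(n)$ counts the prime factors of $n$ with multiplicity.

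Multiplicative actions are to dilation invariant patterns what $\Z$-actions are to arithmetic progressions. Parametrizing the solutions of a homogeneous quadratic equation in three variables leads to the averages
\begin{equation}\label{eq:avg}
\E_{1\le m,n\le N}T_{R_1(m,n)}F_1\cdots T_{R_\ell(m,n)}F_\ell ,
\end{equation}
where the $R_i$ are quotients of binary forms. For $\ell=1$ the spectral theorem turns \eqref{eq:avg} into a question about multiplicative functions. This is the starting point of the theorems on pairs due to Frantzikinakis and Host \cite{FH} and to Frantzikinakis, Klurman and Moreira \cite{FKM}. No such reduction is known for $\ell\ge2$.

In \cite[Conjectures 1 and 2]{Fr}, Frantzikinakis considered finitely generated actions and rational functions $R_i$ that factor into linear forms. He conjectured that \eqref{eq:avg} always converges in $L^2(\mu)$, and that multiple recurrence holds when the $R_i$ are suitably normalized. He proved convergence and recurrence when the $R_i$ are pairwise independent linear forms \cite[Theorem 2.1]{Fr}, and for certain pairs $R_1,R_2$ in which $R_2$ involves only two linear forms \cite[Theorem 2.2]{Fr}. In these cases he also allows non-commuting actions. Charamaras, Koutsogiannis and Tsinas \cite{CKT} recently proved convergence of the one-variable averages for several commuting finitely generated actions. These results do not cover, for instance, three iterates that are each a product of two linear forms.

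We treat any number of iterates, and we allow an irreducible quadratic factor.

\begin{definition}
Rational functions $R_1,\dots,R_\ell$ form an \emph{admissible family} if there are an irreducible quadratic form $P_0$ and pairwise non-proportional nonzero linear forms $P_1,\dots,P_s$ in $\Z[m,n]$ such that
\[
R_i=c_i\prod_{j=0}^sP_j^{k_{ij}}\qquad\text{with }c_i\in\Q^\times\text{ and }k_{ij}\in\Z .
\]
\end{definition}

The exponents of $P_0$ may all be zero. The points at which some $P_j$ vanishes have density zero and are ignored in averages. Actions $T_1,\dots,T_\ell$ \emph{commute} if all the maps $T_{i,r}$ do. The case $T_1=\dots=T_\ell$ of our first theorem contains the convergence conjecture for finitely generated actions.

\begin{Maintheorem}\label{thm:A}
Let $R_1,\dots,R_\ell$ be admissible and let $T_1,\dots,T_\ell$ be commuting finitely generated multiplicative actions on $(X,\mu)$. For all $F_1,\dots,F_\ell\in L^\infty(\mu)$, the averages
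\[
\E_{1\le m,n\le N}T_{1,R_1(m,n)}F_1\cdots T_{\ell,R_\ell(m,n)}F_\ell
\]
converge in $L^2(\mu)$ as $N\to\infty$.
\end{Maintheorem}

Recurrence needs a hypothesis: it fails along $2m^2$ for the rotation on two points by the Liouville function. The next theorem shows that finite rotations are the only obstruction.

\begin{Maintheorem}\label{thm:B}
For an admissible family $R_1,\dots,R_\ell$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item For all commuting finitely generated multiplicative actions $T_1,\dots,T_\ell$ and every set $A$ with $\mu(A)>0$,
\[
\lim_{N\to\infty}\E_{1\le m,n\le N}\mu\big(A\cap T_{1,R_1(m,n)}^{-1}A\cap\dots\cap T_{\ell,R_\ell(m,n)}^{-1}A\big)>0 .
\]
\item For every homomorphism $f$ from $\Q_{>0}$ to a finite abelian group, there are $m,n\in\N$ such that $|R_1(m,n)|,\dots,|R_\ell(m,n)|$ all belong to the kernel of $f$.
\end{enumerate}
\end{Maintheorem}

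\begin{corollary}\label{cor:point}
Let $R_1,\dots,R_\ell$ be admissible, let $v_0\in\Z_{\ge0}^2\setminus\{0\}$, and let $L$ be a nonzero rational linear form with $L(v_0)=0$. If $R_i=L^{k_i}R_i'$ with $k_i\in\Z$ and $R_i'(v_0)=1$ for every $i$, then both properties in Theorem~\ref{thm:B} hold.
\end{corollary}

In particular, the normalization used in \cite[Theorem 2.2]{Fr} suffices for every $\ell$. It asks that $R_i(v_0)=1$ for all $i$, except that $R_1$ may have a simple zero at $v_0$ instead. Each of the two conjectures in \cite{Fr} has a further clause about actions that are not finitely generated. We prove nothing about those clauses.

\subsection{Pythagorean triples}

Much of this subject grew out of the question of Erd\H{o}s and Graham on monochromatic solutions of $x^2+y^2=z^2$. Recurrence of sets of positive measure along Pythagorean triples was proved for finite rotations in \cite{FKM}, for pretentious actions by Frantzikinakis and Mountakis \cite{FM}, and for all compact group rotations by Azevedo and Moreira \cite{AM}. It fails for general actions; see \cite[Section 1.1]{FM}. Frantzikinakis and Mountakis suggested that it should hold for finitely generated ones, and to this end posed the vanishing of certain triple correlations as a problem \cite[Section 1.4]{FM}.

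Part (i) below solves their problem, in the stronger form of norm convergence. A function is \emph{orthogonal to the pretentious factor} if its spectral measure gives no mass to the completely multiplicative functions $f$ such that $\sum_p\big(1-\operatorname{Re}(f(p)\overline{\chi(p)}p^{-it})\big)/p<\infty$ for some Dirichlet character $\chi$ and some $t\in\R$.

\begin{Maintheorem}\label{thm:C}
Let $T$ be a finitely generated multiplicative action on $(X,\mu)$.
\begin{enumerate}[label=(\roman*)]
\item If $F,G,H\in L^\infty(\mu)$ and one of $F,G$ is orthogonal to the pretentious factor, then
\[
\lim_{N\to\infty}\Big\|\E_{1\le n<m\le N}T_{mn}F\cdot T_{m^2-n^2}G\cdot T_{m^2+n^2}H\Big\|_{L^2(\mu)}=0 .
\]
\item Let $a,b,c\in\N$ be squares with $c\in\{a,b,a+b\}$. If $\mu(A)>0$, then there are distinct $x,y,z\in\N$ with $ax^2+by^2=cz^2$ and $\mu(A\cap T_x^{-1}A\cap T_y^{-1}A\cap T_z^{-1}A)>0$.
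\end{enumerate}
\end{Maintheorem}

\subsection{The main theorem}

The three theorems follow from a statement about prime factors. Fix a partition of the primes into nonempty sets $\PP_1,\dots,\PP_d$. Let $\Om\colon\Q^\times\to\Z^d$ be the homomorphism that sends every $p\in\PP_i$ to the $i$-th basis vector, and put $\Om(0)=0$. For forms $P_0,\dots,P_s$ as above, let
\[
W(v)=\big(\Om(P_0(v)),\dots,\Om(P_s(v))\big)\in\ZZ:=(\Z^d)^{s+1},\qquad v\in\Z^2 .
\]
Part of $W(v)$ may be dictated by congruences. For example, the parity of the number of prime factors $\equiv3\bmod4$ of an odd $n\in\N$ depends only on $n\bmod 4$. To account for this, in Section~\ref{sec:Lambda} we attach a subgroup $\Lambda_K\subset\Z^d$ to each field $K$ of degree at most two. With $K$ the splitting field of $P_0$, we set
\[
\Lambda=\Lambda_K\times\Lambda_\Q^{\,s}\subset\ZZ .
\]

\begin{Maintheorem}\label{thm:D}
Let $U\subset\R^2$ be a Jordan measurable set of positive measure, $v_0\in\Z^2$ and $q\in\N$. Let $\nu_N$ be the distribution of $W(v)$ when $v$ is uniform in $NU\cap(v_0+q\Z^2)$.
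\begin{enumerate}[label=(\roman*)]
\item For every $h\in\Lambda$ we have $\sum_{w\in\ZZ}|\nu_N(w+h)-\nu_N(w)|\to0$ as $N\to\infty$.
\item The image of $\nu_N$ in $\ZZ/\Lambda$ converges in $\ell^1$ to a probability measure $\bar\nu$.
\end{enumerate}
\end{Maintheorem}

When $d=1$ we have $\Om=\Omega$ and $\Lambda=\ZZ$, and we obtain a pointwise theorem.

\begin{corollary}\label{cor:ue}
Let $S_0,\dots,S_s$ be commuting continuous maps of a compact metric space $X$ with a unique common invariant probability measure $\mu$. For all $F\in C(X)$ and $x\in X$,
\[
\lim_{N\to\infty}\E_{1\le m,n\le N}F\big(S_0^{\Omega(P_0(m,n))}\cdots S_s^{\Omega(P_s(m,n))}x\big)=\int_XF\,d\mu .
\]
\end{corollary}

One linear form is the case treated in \cite{BR}, and $m^2+n^2$ is the case treated by Donoso, Le, Moreira and Sun \cite{DLMS}; see \cite{CD} for other number fields. The corollary also covers $S^{\Omega(m^3+n^3)}$, about which Qi and Zheng asked in \cite{QZ} (see also \cite{WY}).

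The proof of Theorem~\ref{thm:D} starts from the key idea of \cite{DLMS}, which builds on \cite{BR}. The Tur\'an--Kubilius inequality lets one restrict an average to the multiples of a typical prime. An average over a dilated Jordan set barely changes under multiplication by a number close to $1$. Hence nearby primes can be exchanged, and Hecke's theorem supplies many of them. We use this to treat a single form and then, together with methods of \cite{FH,GTmob}, test functions on $\ZZ$ that are products of functions of one coordinate.

The main difficulty is that the test functions arising from \eqref{eq:avg} are not products, so Gowers norms do not control them. Here the exchange of primes is used in a new way. Combined with translations, it produces about $B^{9/2}$ copies of our average that involve only $O(B^4)$ polynomials in total, any two copies having at most one polynomial in common. Suppose a test function is nearly orthogonal to all products. In the sieve model for the small prime factors, the probability that it has a large mean over the copies is $\exp(-cB^{9/2})$. The large prime factors are beyond the sieve, but there are only $\exp(O(B^4\log B))$ possibilities for their contribution, so a union bound disposes of them.

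\subsection{Outline of the article}

Section~\ref{sec:background} collects the tools and defines $\Lambda_K$. Theorem~\ref{thm:D} is proved in Section~\ref{sec:main}, and the other results are deduced from it in Section~\ref{sec:applications}. Section~\ref{sec:questions} has some questions. Three general estimates are proved in the appendix.

\section{Background}\label{sec:background}

\subsection{Notation}

We write $\E_{x\in A}$ for the average over a finite set $A$ and $\D$ for the closed unit disc. We fix a non-principal ultrafilter on $\N$ and write $\Lim$ for the limit in $N$ along it. ``For most $N$'' means for all $N$ in some member of the ultrafilter. A bounded sequence tends to $0$ if its $\Lim$ is $0$ for every choice of ultrafilter.

In this section $K$ is $\Q$ or a quadratic field, $r=[K:\Q]$, $\OO$ is the ring of integers and $K_\infty=K\otimes\R$. We fix a basis of $\OO$ containing $1$ and let $\|\cdot\|$ be the corresponding sup norm on $K_\infty$. The absolute norm of an element or an ideal is denoted by $\NN$. A set of prime ideals is \emph{convergent} or \emph{divergent} according to the behaviour of $\sum 1/\NN\fp$.

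A \emph{cell} $C$ in $\OO$ consists of a Jordan measurable set $U\subset K_\infty$ of positive measure and a residue class $v_0+q\OO$, where $q\in\N$ is called the modulus. For real $t>0$ put
\[
C_t=tU\cap(v_0+q\OO).
\]
Cells in $\Z^2$ are defined in the same way. These are the dilated F\o lner sequences of \cite{DLMS} with a congruence condition added.

\subsection{Distribution of prime ideals}

Let $\mathbb A^\times$ be the idele group of $K$, with module $|\cdot|$. Let $\mathcal U_q$ be the group of units of $\widehat\OO=\prod_\fp\OO_\fp$ that are $\equiv1\bmod q$, and put
\[
\GG_q=\mathbb A^\times/K^\times\mathcal U_q .
\]
This is the product of $\R_{>0}\subset K_\infty^\times$ and a compact group, and the map $K_\infty^\times\to\GG_q$ is open. For $\fp\nmid q$, let $\varpi_\fp$ be a uniformizer at $\fp$, viewed as an idele, and let $[\fp]\in\GG_q$ be the class of $\varpi_\fp^{-1}$. Its module is $\NN\fp$. If $[\fp]$ is the image of $z\in K_\infty^\times$, then $z\varpi_\fp\in K^\times\mathcal U_q$, so $z$ is an element of $1+q\OO$ that generates $\fp$.

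The prime ideal theorem and Hecke's equidistribution theorem \cite[Chapter XV, \S5]{Lang} give the following.

\begin{theorem}[Hecke]\label{thm:hecke}
For every nonempty open $V\subset\GG_q$ there is $c>0$ such that, for all large real $t$, at least $ct^r/\log t$ prime ideals $\fp\nmid q$ satisfy $[\fp]\in tV$.
\end{theorem}

In particular, each coset of an open subgroup of $\GG_q$ contains $[\fp]$ for a divergent set of $\fp$.

\subsection{Exchanging nearby primes}

We use the Tur\'an--Kubilius inequality in its dual form (cf.\ \cite[Chapter 4]{El}).

\begin{lemma}\label{lem:TK}
For each $N$, let $G_N$ be a $\D$-valued random variable on a probability space with events $D_\fp$, $\fp\nmid q$. Suppose that, as $N\to\infty$, $\Pr(D_\fp)\to1/\NN\fp$ and $\Pr(D_\fp\cap D_{\fp'})\to1/\NN(\fp\fp')$ for $\fp\ne\fp'$. Then
\[
\sum_{\fp\nmid q}\frac1{\NN\fp}\big|\Lim\mathbb E(G_N\mid D_\fp)-\Lim\mathbb E(G_N)\big|^2\le1 .
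\]
\end{lemma}

\begin{proof}
For the limiting inner product, the functions $1_{D_\fp}-1/\NN\fp$ are orthogonal and have squared norm at most $1/\NN\fp$. Apply Bessel's inequality.
\end{proof}

\begin{lemma}\label{lem:sector}
Let $C$ be a cell in $\OO$ of modulus $q$, let $G_N\colon\OO\to\D$, and let $\eps>0$. For arbitrarily large $B\in\N$ there is a set $\Pi\subset1+q\OO$ of $\lceil\sqrt B\rceil$ elements such that:
\begin{enumerate}[label=(\alph*)]
\item $\|\pi\|\le2B$ for $\pi\in\Pi$, and the norms $\NN\pi$ are distinct rational primes that exceed $B/2$, are unramified in $K$, and lie in a single class $\PP_i$;
\item $\big|\Lim\E_{v\in C_{N/B}}G_N(\pi v)-\Lim\E_{v\in C_N}G_N(v)\big|<\eps$ for every $\pi\in\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an open neighbourhood $V$ of $1$ in $K_\infty^\times$ whose elements $z$ satisfy $\|z\|<2$, $2^{-1/2}<\NN z<2^{1/2}$ and $\vol(zU\triangle U)<\eps\vol(U)/4$. Call $\fp\nmid q$ \emph{good} if it is unramified of degree one and the limiting means of $G_N$ on $C_N\cap\fp$ and on $C_N$ differ by less than $\eps/2$. By Lemma~\ref{lem:TK}, the other prime ideals form a convergent set.

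Let $B=2^k$. By Theorem~\ref{thm:hecke}, there are $\gg B^r/\log B$ prime ideals with a generator $\pi\in BV\cap(1+q\OO)$. These sets of ideals are disjoint for different $k$, and their members have norm $\asymp B^r$. Since $\sum1/k$ diverges, at least half of the members are good for infinitely many $k$. The pigeonhole principle then gives a set $\Pi$ of generators of good ideals that satisfies (a). As $\pi\equiv1\bmod q$,
\[
\pi C_{N/B}=N(\pi/B)U\cap\pi\OO\cap(v_0+q\OO).
\]
Because $\pi/B\in V$, the uniform measures on this set and on $C_N\cap\pi\OO$ are within $\eps/2$ in $\ell^1$ for large $N$. This gives (b).
\end{proof}

\subsection{The group \texorpdfstring{$\Lambda_K$}{Lambda K}}\label{sec:Lambda}

A subgroup $\Lambda'\subset\Z^d$ is \emph{congruential} for $K$ if there are $q\in\N$ and a homomorphism $\rho\colon\GG_q\to\Z^d/\Lambda'$ with open kernel such that
\begin{equation}\label{eq:congr}
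\Om(\NN\fp)\equiv\rho([\fp])\pmod{\Lambda'}
\end{equation}
for all $\fp\nmid q$ outside a convergent set. Such a $\rho$ has finite image.

\begin{lemma}\label{lem:Lambda}
There is a congruential subgroup $\Lambda_K$ contained in all the others. If $d=1$, then $\Lambda_K=\Z$.
\end{lemma}

\begin{proof}
Let $\Lambda',\Lambda''$ be congruential, with homomorphisms $\rho',\rho''$ that we may define on the same $\GG_q$. Each value of $(\rho',\rho'')$ is attained on a divergent set of primes, hence at a prime where both congruences hold. So $(\rho',\rho'')$ takes values in the image of the injection $\Z^d/(\Lambda'\cap\Lambda'')\to\Z^d/\Lambda'\times\Z^d/\Lambda''$, and $\Lambda'\cap\Lambda''$ is congruential.

Let $D$ be the finite set of values that $\Om(\NN\fp)$ takes on divergent sets. The group $\langle D\rangle$ is congruential, with $\rho=0$. If $\Lambda'\subset\langle D\rangle$ is congruential, then the image of $D$ modulo $\Lambda'$ equals the image of $\rho$, which is a group. Hence $[\langle D\rangle:\Lambda']\le|D|$. Take $\Lambda_K$ to be such a subgroup of maximal index. If $d=1$, then $D=\{1\}$.
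\end{proof}

\subsection{Higher order Fourier analysis}

Fix $\kappa\in\N$ and let $I_N=(-\kappa N,\kappa N]\cap\Z$. A bounded sequence of functions $f_N$ on $I_N$, extended by zero, is \emph{uniform} if its Gowers norms satisfy $\Lim\|f_N\|_{U^k(I_N)}=0$ for every $k$.

A sequence of real polynomials $\sum_j a_{j,N}n^j$ of bounded degree is \emph{major} if there is $D\in\N$ such that $\|Da_{j,N}\|_{\R/\Z}=O(N^{-j})$ for all $j\ge1$ and most $N$. The major sequences form a vector space over $\Q$. A substitution $n\mapsto qn+b_N$, with $q\in\N$ fixed and integers $b_N=O(N)$, does not affect whether a sequence is major.

Below, $G/\Gamma$ is a filtered nilmanifold and $g_N\colon\Z\to G$ are polynomial sequences, as in \cite{GTorb}. A horizontal character is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subset\Z$. We use four known results.

\begin{enumerate}[label=(F\arabic*)]
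\item\label{F1} (Generalized von Neumann theorem \cite[Proposition 7.1]{GTlin}.) Let $L_1,\dots,L_t$ be pairwise non-proportional integer linear forms on $\Z^2$, and let $f_{1,N},\dots,f_{t,N}$ be bounded, one of them uniform. Then $\Lim\E_{v\in C_N}\prod_jf_{j,N}(L_j(v))=0$ for every cell $C$.

\item\label{F2} (Inverse theorem \cite[Theorem 1.3]{GTZ}.) A bounded sequence $f_N$ is uniform provided that $\Lim\E_{n\in I_N}f_N(n)F(g_N(n)\Gamma)=0$ for all $G/\Gamma$, all $g_N$ and all Lipschitz $F$.

\item\label{F3} (Factorization \cite[Theorem D.4]{GTZ}.) For most $N$ one can write $g_N=\epsilon_Ng_N'\gamma_N$ as follows. On $I_N$, the sequence $\epsilon_N$ is bounded and has increments $O(1/N)$. The sequence $\gamma_N(n)\Gamma$ has a fixed period and takes values in a fixed finite set of rational points. The polynomial sequence $g_N'$ takes values in a fixed connected rational subgroup $G'$. For every finite index subgroup $\Gamma'\subset G'\cap\Gamma$ it is \emph{totally equidistributed} in $G'/\Gamma'$, that is, equidistributed in the limit along every cell with $U\subset(-\kappa,\kappa]$.

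\item\label{F4} (Quantitative Leibman theorem \cite[Theorem 2.9]{GTorb}.) Given $G/\Gamma$, a Lipschitz function $F$ of mean zero and $\delta>0$, there is a finite set $\mathcal H$ of nontrivial horizontal characters with the following property. If $C$ is a cell in $\Z$ for which $U$ is an interval, and $|\Lim\E_{n\in C_N}F(g_N(n)\Gamma)|\ge\delta$, then $\eta\circ g_N$ is major for some $\eta\in\mathcal H$.
\end{enumerate}
In \ref{F4} the cited theorem is applied after parametrizing the progression $C_N$ by an interval, so $\mathcal H$ depends on neither $C$ nor $g_N$. Conversely, if $\eta\neq0$ and $\eta\circ g_N$ is major, then $e^{2\pi i\eta(g_N(n))}$ is nearly constant on some cell, so $g_N$ is not totally equidistributed.

\section{Proof of Theorem \ref{thm:D}}\label{sec:main}

Multiplying a form by a constant only translates $W$. If $P_0=am^2+bmn+cn^2$, then $aP_0$ is the norm of $am+\frac12(b+\sqrt{b^2-4ac})n$. We therefore assume from now on that
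\[
P_0=N_{K/\Q}\circ\xi_0\qquad\text{for an injective homomorphism }\xi_0\colon\Z^2\to\OO .
\]

The image of a cell under $\xi_0$ is a finite disjoint union of cells in $\OO$, and every rational linear form on $K$ has the shape $v\mapsto\Tr(\gamma v)$. So in proving part (i) we may let $v$ range over a cell in $\OO$ and take
\begin{equation}\label{eq:model}
P_0(v)=N_{K/\Q}(v),\qquad P_j(v)=\Tr(\gamma_jv)\quad(1\le j\le s),
\end{equation}
where $\gamma_j\in\OO\setminus\{0\}$ and $\gamma_i/\gamma_j\notin\Q$ for $i\ne j$. We keep this setting until Section~\ref{sec:partii}. If $\Pi$ comes from Lemma~\ref{lem:sector} and $B$ is large, then
\begin{equation}\label{eq:nonprop}
\text{the forms }v\mapsto P_j(\pi v)\quad(1\le j\le s,\ \pi\in\Pi)\quad\text{are pairwise non-proportional.}
\end{equation}
Indeed, for $\pi\ne\pi'$ the number $\gamma_i\pi/(\gamma_j\pi')$ has valuation $1$ at $\pi\OO$ and valuation $0$ at the conjugate prime, so it is not rational.

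\subsection{Roadmap of the proof of part (i)}

The first step concerns a single form.

\begin{proposition}\label{prop:one}
Let $K$ be $\Q$ or a quadratic field, $C$ a cell in its ring of integers, $h\in\Lambda_K$ and $\phi_N\colon\Z^d\to\D$. Then
\[
\Lim\E_{v\in C_N}\Big(\phi_N\big(\Om(\NN v)+h\big)-\phi_N\big(\Om(\NN v)\big)\Big)=0 .
\]
\end{proposition}

A \emph{product function} on $\ZZ$ is a function $w\mapsto\prod_{j=0}^s\phi_j(w_j)$ with $\phi_j\colon\Z^d\to[-1,1]$. The second step is Theorem~\ref{thm:D}(i) tested against such functions.

\begin{proposition}\label{prop:product}
For every cell $C$, every $h\in\Lambda$ and all product functions $\Phi_N$,
\[
\Lim\E_{v\in C_N}\big(\Phi_N(W(v)+h)-\Phi_N(W(v))\big)=0 .
\]
\end{proposition}

To pass to arbitrary test functions we need three lemmas, which are proved in the appendix. The first is the weak regularity lemma of Frieze and Kannan \cite{FKan}.

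\begin{lemma}\label{lem:reg}
For every $\eta>0$ there is $J=J(\eta,s)$ with the following property. For every product probability measure $\tau=\tau_0\otimes\dots\otimes\tau_s$ on $\ZZ$ and every $\Phi\colon\ZZ\to[-1,1]$, there is $\Phi'\colon\ZZ\to[-1,1]$, a sum of $J$ product functions, such that $|\int(\Phi-\Phi')\Psi\,d\tau|\le\eta$ for all product functions $\Psi$.
\end{lemma}

The second is a large deviation form of the counting argument for linear hypergraphs in \cite{KNRS}.

\begin{lemma}\label{lem:tail}
Let $(Y_x)$ be finitely many independent random variables. Let $(e_i)_{i\in I}$ be a finite family of sets of indices with $|e_i\cap e_{i'}|\le1$ for $i\ne i'$. For each $i$, let $\Psi_i\in[-1,1]$ be a function of $(Y_x)_{x\in e_i}$ such that
\[
\Big|\mathbb E\Big(\Psi_i\prod_{x\in e_i}\phi_x(Y_x)\Big)\Big|\le2^{-|I|}
\]
for all $[-1,1]$-valued functions $\phi_x$. Then $\Pr\big(|\E_{i\in I}\Psi_i|\ge\delta\big)\le4e^{-\delta^2|I|/4}$ for $0<\delta\le1$.
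\end{lemma}

The third is an upper bound version of the Kubilius model (cf.\ \cite[Chapter 3]{El}). What matters is that the loss is only $\exp(O(V\log V))$, whatever the coefficients of the polynomials.

\begin{lemma}\label{lem:sieve}
Let $F_1,\dots,F_V\in\Z[m,n]$ be pairwise non-proportional polynomials of degree $1$ or $2$, irreducible over $\Q$, and put $Y(v)=(\Om(F_x(v)))_{x\le V}$. Let $C$ be a cell in $\Z^2$ for which $U$ is an axis-parallel rectangle, and let $0<\eps<1$. There are a finite set $\mathcal T\subset(\Z^d)^V$ and product probability measures $\sigma_N=\bigotimes_x\sigma_{x,N}$ such that, for all large $N$ and all $\cB\subset(\Z^d)^V$,
\[
\Pr_{v\in C_N}\big(Y(v)\in\cB\big)\le\eps+\Big(\frac{4000V}{\eps}\Big)^{dV}\max_{t\in\mathcal T}\sigma_N(\cB-t).
\]
\end{lemma}

The two propositions are proved in the next subsections. We first show how the five statements combine.

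\begin{proof}[Proof of Theorem~\ref{thm:D}(i)]
Identify $\OO$ with $\Z^2$ by means of its basis. By approximation we may assume that $U$ is an axis-parallel rectangle. If the claim fails for $h\in\Lambda$, then for a suitable ultrafilter there are $\Phi_N\colon\ZZ\to[-1,1]$ and $c\in(0,1]$ with
\[
\Lim\E_{v\in C_N}\big(\Phi_N(W(v)+h)-\Phi_N(W(v))\big)=2c .
\]
Apply Lemma~\ref{lem:sector} to half of this difference with $\eps=c/2$. We take $B$ large in terms of $c$, $d$, the cell and the forms. Let $Q\subset q\OO$ be the set of the $B^4$ points with both coordinates in $\{q,2q,\dots,B^2q\}$, and put $I=\Pi\times Q$. The sets $C_{N/B}$ are asymptotically invariant under translation by $q\OO$. Hence, for every $(\pi,u)\in I$,
\begin{equation}\label{eq:copy}
\Lim\E_{v\in C_{N/B}}\Big(\Phi_N\big(W(\pi(v+u))+h\big)-\Phi_N\big(W(\pi(v+u))\big)\Big)\ge c .
\end{equation}

\emph{The hypergraph.} To $i=(\pi,u)\in I$ we associate the set $e_i$ consisting of the polynomials in $v$
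\[
P_0(v+u)\qquad\text{and}\qquad P_j(\pi v)+P_j(\pi u)\quad(1\le j\le s),
\]
which we say have types $0,1,\dots,s$. Let $F_1,\dots,F_V$ be the distinct polynomials that occur. By \eqref{eq:nonprop}, they are pairwise non-proportional and each has a well defined type. Each $P_j(\pi u)$ is an integer of size $O(B^3)$. Therefore
\begin{equation}\label{eq:count}
V\le B^4+O(|\Pi|B^3)=O(B^4),\qquad\text{whereas}\qquad|I|\ge B^{9/2}.
\end{equation}

We claim that $|e_i\cap e_{i'}|\le1$ when $i=(\pi,u)$ and $i'=(\pi',u')$ are distinct. If $\pi\ne\pi'$, then by \eqref{eq:nonprop} only the polynomial of type $0$ can be shared. If $\pi=\pi'$, then $u\ne u'$, so the polynomials of type $0$ differ, and at most one linear form $P_j$ vanishes at $\pi(u-u')$.

For $y\in(\Z^d)^V$, let $y_{e_i}\in\ZZ$ list the coordinates of $y$ indexed by $e_i$, in order of type. The vector $b=(\Om(\NN\pi),0,\dots,0)$ does not depend on $\pi\in\Pi$, and $W(\pi(v+u))=Y(v)_{e_i}+b$ for $v\ne-u$. For $\Phi\colon\ZZ\to\R$ and $k\in\{0,1\}$ write
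\[
A_k\Phi(y)=\E_{i\in I}\Phi(y_{e_i}+b+kh).
\]
Averaging \eqref{eq:copy} over $I$ gives
\begin{equation}\label{eq:big}
\Lim\E_{v\in C_{N/B}}(A_1\Phi_N-A_0\Phi_N)(Y(v))\ge c .
\end{equation}

\emph{The decomposition.} Apply Lemma~\ref{lem:sieve} to the sets $C_{N/B}$ with $\eps=c/20$, obtaining $\mathcal T$ and $\sigma_N$. Let $\tau_{j,N}$ be the average of the translates of $\sigma_{x,N}$ by $t_x+b_j+kh_j$, taken over all $x$ of type $j$, $t\in\mathcal T$ and $k\in\{0,1\}$. Each of these translates has density at most $2V|\mathcal T|$ with respect to $\tau_{j,N}$. Apply Lemma~\ref{lem:reg} to $\Phi_N$ and $\bigotimes_j\tau_{j,N}$ with
\[
\eta=2^{-|I|}(2V|\mathcal T|)^{-s-1},
\]
which is independent of $N$. Write $\Phi_N=\Phi_N'+2\Phi_N''$, so that $|\Phi_N''|\le1$.

Up to $o(N^2)$ points, each set $\pi(C_{N/B}+u)$ is a finite disjoint union of sets $C'_N$, where the $C'$ are cells of modulus $q\NN\pi$. By Proposition~\ref{prop:product}, the function $\Phi_N'$ contributes $0$ to \eqref{eq:big}.

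For $k\in\{0,1\}$ let $\cB=\{y:|A_k\Phi_N''(y)|\ge c/20\}$. Fix $t\in\mathcal T$. The densities just mentioned can be absorbed into a product function, so by the choice of $\eta$ the functions $\Psi_i(y)=\Phi_N''(y_{e_i}+t_{e_i}+b+kh)$ satisfy the hypothesis of Lemma~\ref{lem:tail} under $\sigma_N$. Thus $\sigma_N(\cB-t)\le4\exp(-c^2|I|/1600)$. By Lemma~\ref{lem:sieve} and \eqref{eq:count}, for large $N$,
\[
\Pr_{v\in C_{N/B}}\big(Y(v)\in\cB\big)\le\frac c{20}+4\exp\Big(O(B^4\log B)-\frac{c^2B^{9/2}}{1600}\Big)\le\frac c{10},
\]
since $B$ is large. It follows that $|\E_vA_k\Phi_N''(Y(v))|\le3c/20$ for $k=0,1$. The left side of \eqref{eq:big} is therefore at most $3c/5$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:one}}

The argument is a variant of the proof of the main theorem of \cite{DLMS}. All the relevant averages are collected into one function on a group, and the chain of approximate matchings used there is replaced by the fact that the periods of this function form a subgroup.

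For an idele $x$ put $\Om(x)=\sum_\fp\ord_\fp(x)\Om(\NN\fp)$. On the principal idele of $v\in K^\times$ this equals $\Om(\NN v)$. Define the finite set of ideles
\[
C_N(x)=K^\times x\cap\big(NU\times(v_0+q\widehat\OO)\big),
\]
so that $C_N(1)=C_N\setminus\{0\}$. The elements $v\in K^\times$ with $vx\in C_N(x)$ are the nonzero points of a coset of a fractional ideal that lie in $Nx_\infty^{-1}U$. Counting lattice points gives $|C_N(x)|\sim|C_N|/|x|$. Put
\[
u(k,x)=\Lim\E_{z\in C_N(x)}\phi_N(k+\Om(z)),\qquad k\in\Z^d .
\]
This depends only on the class of $x$ in $\GG_q$. So $u$ is a function on the group $H=\Z^d\times\GG_q$, whose operation we write as a product. We must show that $u(h,1)=u(0,1)$.

For $z\in K_\infty^\times$ we have $|u(k,xz)-u(k,x)|\le2\vol(z^{-1}U\triangle U)/\vol(U)$. Hence $u$ is uniformly continuous. For $\fp\nmid q$, the elements of $C_N(x)$ with positive valuation at $\fp$ form the set $\varpi_\fp C_N(x\varpi_\fp^{-1})$, and similarly for two primes. Thus Lemma~\ref{lem:TK} applies. With $s_\fp=(\Om(\NN\fp),[\fp])\in H$ it gives
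\begin{equation}\label{eq:energy}
\sum_{\fp\nmid q}\frac{|u(gs_\fp)-u(g)|^2}{\NN\fp}\le1\qquad\text{for every }g\in H .
\end{equation}

Let $H_0=\{t\in H:u(gt)=u(g)\text{ for all }g\in H\}$, a closed subgroup. Let $D$ be the finite set of differences $\Om(\NN\fp')-\Om(\NN\fp)$. We claim that
\begin{equation}\label{eq:period}
\text{for every }c\in\GG_q\text{ there is }\delta(c)\in D\text{ with }(\delta(c),c)\in H_0 .
\end{equation}

Let $V$ be a small open neighbourhood of the identity in $\GG_q$. By Theorem~\ref{thm:hecke}, for each large $n$ there are sets $B_n\subset\{\fp:[\fp]\in2^nV\}$ and $B_n'\subset\{\fp:[\fp]\in2^ncV\}$, each with $\sum1/\NN\fp\gg1/n$, on each of which $\Om(\NN\fp)$ is constant. The $B_n$ are pairwise disjoint, and so are the $B_n'$. Some pair $(b,b')$ of constant values occurs for all $n$ in a set $M$ with $\sum_{n\in M}1/n=\infty$. Put $t=(b'-b,c)$. For any $g\in H$, we apply \eqref{eq:energy} at $gt$ and at $g$ and obtain
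\[
\sum_{n\in M}\frac1n\Big(\min_{\fp\in B_n}|u(gts_\fp)-u(gt)|^2+\min_{\fp'\in B_n'}|u(gs_{\fp'})-u(g)|^2\Big)<\infty .
\]
So the two minima are simultaneously as small as we like for some $n\in M$. For $\fp\in B_n$ and $\fp'\in B_n'$, the elements $ts_\fp$ and $s_{\fp'}$ differ by an element of $\{0\}\times VV^{-1}$. Therefore
\[
\sup_{g\in H}|u(gt)-u(g)|\le\sup_{g\in H}\ \sup_{z\in VV^{-1}}|u(g\cdot(0,z))-u(g)| .
\]
Now shrink $V$ to the identity along a sequence on which $b'-b$ is constant. This proves \eqref{eq:period}.

Let $\Lambda'=\{k\in\Z^d:(k,1)\in H_0\}$. Then $\rho(c)=\delta(c)+\Lambda'$ defines a homomorphism $\GG_q\to\Z^d/\Lambda'$ with finite image. Its kernel $\{c:(0,c)\in H_0\}$ is closed and of finite index, hence open. Modulo $H_0$ we have $s_\fp\equiv(k_\fp,1)$, where $k_\fp=\Om(\NN\fp)-\delta([\fp])$ takes finitely many values. By \eqref{eq:energy}, any value taken on a divergent set belongs to $\Lambda'$. So \eqref{eq:congr} holds outside a convergent set and $\Lambda'$ is congruential. We conclude that $h\in\Lambda_K\subset\Lambda'$. \qed

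\subsection{Proof of Proposition \ref{prop:product}}

We need the structure theorem of \cite{FH} for arbitrary functions of $\Om(n)$; see \cite[Theorem 2.3]{Fr} for a version that concerns a fixed action. The treatment of pairs of primes below follows the Type II argument of \cite{GTmob}.

The \emph{atoms of level $l$} are the sets $(iN/l!,(i+1)N/l!]\cap(b+l!\Z)$ that partition $I_N$. Each of them comes from a cell. Let $\mathsf E_l$ be the conditional expectation with respect to this partition, and let $\|\cdot\|_2$ be the normalized $L^2$ norm on $I_N$.

\begin{lemma}\label{lem:structure}
Let $f_N=\phi_N\circ\Om$ with $\phi_N\colon\Z^d\to\D$. There are $f_N'\colon I_N\to\D$ such that $f_N-f_N'$ is uniform on $I_N$ and $\lim_{l\to\infty}\Lim\|f_N'-\mathsf E_lf_N\|_2=0$.
\end{lemma}

\begin{proof}
The numbers $a_l=\Lim\|\mathsf E_lf_N\|_2^2$ increase to a limit $a\le1$. Let $l_N$ be the largest $l\le N$ with $\big|\|\mathsf E_lf_N\|_2^2-a_l\big|\le1/l$, and put $f_N'=\mathsf E_{l_N}f_N$. For each $l$ we have $l_N\ge l$ for most $N$. Hence $\Lim\|f_N'-\mathsf E_lf_N\|_2^2=a-a_l$, and $f_N-f_N'$ has limiting mean zero on every atom of every level.

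We check the condition in \ref{F2}. Factor $g_N$ as in \ref{F3}. On an atom of high level, $\gamma_N(n)\Gamma$ is a constant $\gamma\Gamma$ and $\epsilon_N(n)$ is close to a constant. There $F(g_N(n)\Gamma)$ is uniformly close to $F'(g_N'(n)\Gamma')$, where $\Gamma'=G'\cap\Gamma\cap\gamma\Gamma\gamma^{-1}$ and $F'$ is Lipschitz. The mean of $F'$ contributes nothing. So it suffices to show that
\[
\Lim\E_{n\in C_N}\big(f_N(n)-f_N'(n)\big)\psi_N(n)=0,\qquad\psi_N(n)=F'(g_N'(n)\Gamma'),
\]
when $C_N$ is an atom, $|F'|\le1$ and $\int F'=0$. The term with $f_N'$ vanishes by total equidistribution, after approximating $f_N'$ by $\mathsf E_lf_N$.

Suppose that $c=|\Lim\E_{n\in C_N}f_N(n)\psi_N(n)|$ is positive. Apply Lemma~\ref{lem:sector} with $K=\Q$ and $\eps=c/2$. The value $f_N(pn)$ is the same for all $p\in\Pi$. Averaging over $p$ and using the Cauchy--Schwarz inequality, we get
\[
\E_{p,p'\in\Pi}\Lim\E_{n\in C_{N/B}}\psi_N(pn)\overline{\psi_N(p'n)}\ge c^2/4 .
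\]
So for some $p\in\Pi$ there are at least $c^2|\Pi|/8$ primes $p'\in\Pi$ for which the limit has modulus at least $c^2/8$. Apply \ref{F4} to the function $F'\otimes\overline{F'}$ on $(G'/\Gamma')^2$. For each such $p'$ we obtain horizontal characters $(\eta,\eta')\ne(0,0)$, from a finite set independent of $B$, such that
\[
\eta(g_N'(pn))+\eta'(g_N'(p'n))\quad\text{is major.}
\]
If $B$ is large, two different primes $p',p''$ give the same pair. Then $\eta'(g_N'(p'n))-\eta'(g_N'(p''n))$ is major. Its coefficient of $n^j$ is that of $\eta'\circ g_N'$ multiplied by $p'^j-p''^j$, which is nonzero for $j\ge1$. Hence $\eta'\circ g_N'$ is major, and then so is $\eta\circ g_N'$. Total equidistribution forces $\eta=\eta'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
Change the coordinates one at a time and use Proposition~\ref{prop:one}. We are reduced to proving
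\begin{equation}\label{eq:goal}
\Lim\E_{v\in C_N}\prod_{j=0}^sf_{j,N}(P_j(v))=0,
\end{equation}
where each $f_{j,N}$ is a $[-1,1]$-valued function of $\Om$, under one of two assumptions. Either $f_{0,N}\circ P_0$ has limiting mean zero on every cell in $\OO$, or some $f_{j,N}$ with $j\ge1$ has limiting mean zero on every cell in $\Z$. Choose $\kappa$ so that $|P_j|<\kappa$ on $U$ for $j\ge1$.

We first remove the quadratic form by K\'atai's method \cite{Ka}, as in \cite{FH}. Let $g_{1,N},\dots,g_{s,N}$ be $\D$-valued functions on $I_N$, one of them uniform. We claim that
\begin{equation}\label{eq:katai}
\Lim\E_{v\in C_N}f_{0,N}(P_0(v))\prod_{j=1}^sg_{j,N}(P_j(v))=0 .
\end{equation}
Suppose the left side has modulus $c>0$, and apply Lemma~\ref{lem:sector} with $\eps=c/2$. The function $f_{0,N}(P_0(\pi v))$ does not depend on $\pi\in\Pi$. On $C_{N/B}$, its limiting inner product with each of the functions $\prod_jg_{j,N}(P_j(\pi v))$, $\pi\in\Pi$, has modulus at least $c/2$. These functions are orthogonal in the limit, by \eqref{eq:nonprop} and \ref{F1}. Bessel's inequality gives $|\Pi|\le4/c^2$, which is false for large $B$.

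By \eqref{eq:katai} and Lemma~\ref{lem:structure}, we may replace $f_{j,N}$ in \eqref{eq:goal} by $f_{j,N}'$ for all $j\ge1$. A linear form takes each value $O(N)$ times on $C_N$. So we may then replace $f_{j,N}'$ by $\mathsf E_lf_{j,N}$, with an error that tends to $0$ as $l\to\infty$. Under the second assumption, one of the functions $\mathsf E_lf_{j,N}$ tends to $0$ uniformly. Under the first, split $C_N$, up to $o(N^2)$ points, into finitely many cells on which $\prod_{j\ge1}(\mathsf E_lf_{j,N})(P_j(v))$ is constant. In both cases \eqref{eq:goal} follows.
\end{proof}

\subsection{Proof of part (ii)}\label{sec:partii}

We return to $v\in\Z^2$. Put $P=P_0P_1\cdots P_s$ and $K_0=K$. For $j\ge1$ put $K_j=\Q$ and $\xi_j=P_j$. Let $\rho_j$ and $q_j$ be the homomorphism and the modulus attached to $\Lambda_{K_j}$. Call a prime ideal of $K_j$ \emph{exceptional} if it divides $q_j$ or violates \eqref{eq:congr}. On the ideles of $K_j$ consider the locally constant homomorphism
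\[
\psi_j(x)=\Om(x)+\rho_j(x)\in\Z^d/\Lambda_{K_j}.
\]
It vanishes on $\mathcal U_{q_j}$, and on the whole local group $K_{j,\fp}^\times$ if $\fp$ is not exceptional. On a principal idele $\xi$ it equals $\Om(\NN\xi)$.

For $p\le\infty$ and $x\in\Q_p^2$ with $P(x)\ne0$, regard $\xi_j(x)\in(K_j\otimes\Q_p)^\times$ as an idele supported above $p$, and put
\[
\beta_p(x)=\big(\psi_j(\xi_j(x))\big)_{0\le j\le s}\in\ZZ/\Lambda .
\]
Each $\beta_p$ is locally constant. The function $\beta_\infty$ has finite image and is invariant under positive dilations. For $v\in\Z^2$ with $P(v)\ne0$ we have
\begin{equation}\label{eq:local}
W(v)\equiv\beta_\infty(v)+\sum_{p<\infty}\beta_p(v)\pmod\Lambda,
\end{equation}
with finitely many nonzero terms.

Let $\tau(y)$ be the sum of $1/\NN\fp$ over all $j$ and all exceptional primes of $K_j$ that lie above rational primes $p>y$. Then $\tau(y)\to0$. Fix $y_0\ge s+2$ such that $\tau(y_0)<1/2$ and every $p>y_0$ has the following properties: it is unramified in $K$ and divides no $q_j$, the map $\xi_0$ is bijective modulo $p$, and $P$ is nonzero and has no repeated factor modulo $p$. For $y\ge y_0$ let
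\[
X_y=\Big\{x\in\R^2\times\prod_{p\le y}\Z_p^2:\ P\text{ vanishes at no component of }x\Big\},\qquad\beta^{y}(x)=\beta_\infty(x_\infty)+\sum_{p\le y}\beta_p(x_p).
\]

If the modulus of a cell $C$ has no prime factor larger than $y$, then
\begin{equation}\label{eq:conc}
\limsup_{N\to\infty}\Pr_{v\in C_N}\big(W(v)\not\equiv\beta^y(v)\bmod\Lambda\big)\le\tau(y).
\end{equation}
Indeed, by \eqref{eq:local} the congruence can fail only if some $\xi_j(v)$ is divisible by an exceptional $\fp$ above a prime $p>y$. For fixed $\fp$ this has limiting probability $1/\NN\fp$. We may sum the limits because of the uniform bound
\[
|\{v\in C_N:0\ne\xi_j(v)\in\fp\}|\ll N^2/\NN\fp .
\]
This bound is clear for $j\ge1$. For $j=0$ it holds because distinct elements of $\fp$ are at distance $\gg(\NN\fp)^{1/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:D}(ii)]
The points $(v/N,(v)_{p\le y})$ with $v\in C_N$ equidistribute with respect to a measure that is absolutely continuous for Haar measure. The function $\beta^y$ is locally constant on the open set $X_y$, which has full measure. So the distribution of $\beta^y(v)$ converges to a probability measure on the countable set $\ZZ/\Lambda$, and the convergence holds in $\ell^1$. By \eqref{eq:conc} with $y\to\infty$, the distributions of $W(v)\bmod\Lambda$ form a Cauchy sequence in $\ell^1$.
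\end{proof}

We also record the support of the limit. Let $X_y^+=\{x\in X_y:x_\infty\in(0,\infty)^2\}$ and
\[
\cA=\{W(v):v\in\N^2,\ P(v)\ne0\}+\Lambda .
\]

\begin{lemma}\label{lem:atoms}
Let $\bar\nu$ correspond to the squares $\{1,\dots,N\}^2$. For $w\in\ZZ$ the following are equivalent: \textup{(a)} $\bar\nu(w+\Lambda)>0$; \textup{(b)} $w\in\cA$; \textup{(c)} $w+\Lambda=\beta^y(x)$ for some $y\ge y_0$ and $x\in X_y^+$.
\end{lemma}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by \eqref{eq:local}. Assume (c), and rescale so that $x_\infty\in(0,1)^2$. A small neighbourhood of $x$ defines a cell inside the square, with no prime factor of its modulus larger than $y$, on which $\beta^y=w+\Lambda$. Now \eqref{eq:conc} and $\tau(y)<1/2$ give (a).
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:ue}}\label{sec:A}

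Partition the primes according to the value of $(T_{1,p},\dots,T_{\ell,p})$. Then $T_{i,r}=S_i^{\Om(r)}$ for commuting actions $S_1,\dots,S_\ell$ of $\Z^d$. Define affine maps $\alpha_i\colon\ZZ\to\Z^d$ and functions $\Theta(w)\in L^\infty(\mu)$ by
\[
\alpha_i(w)=\Om(c_i)+\sum_jk_{ij}w_j,\qquad\Theta(w)=\prod_{i=1}^\ell S_i^{\alpha_i(w)}F_i .
\]
Since $\Om(R_i(v))=\alpha_i(W(v))$, the average in Theorem~\ref{thm:A} is $\int\Theta\,d\nu_N+o(1)$.

Let $\Delta$ be a subgroup of $\ZZ$ and $w\in\ZZ$. Austin's convergence theorem for commuting $\Z^r$-actions \cite[Theorem 1.1]{Au} provides $M_\Delta(w)\in L^2(\mu)$ such that, for every F\o lner sequence $(\Delta_k)$ in $\Delta$,
\[
\lim_{k\to\infty}\ \sup_{w'\in w+\Delta}\Big\|\E_{h\in\Delta_k}\Theta(w'+h)-M_\Delta(w)\Big\|_{L^2(\mu)}=0 .
\]
Suppose that $\lambda_N$ are positive measures on $w+\Delta$ that are asymptotically $\Delta$-invariant in $\ell^1$, with total mass tending to $a$. For fixed $k$, replacing $\Theta$ by its average over $\Delta_k$ changes $\int\Theta\,d\lambda_N$ by $o(1)$. Hence
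\begin{equation}\label{eq:reiter}
\int\Theta\,d\lambda_N\to aM_\Delta(w)\quad\text{in }L^2(\mu).
\end{equation}

By Theorem~\ref{thm:D}, this applies to the restriction of $\nu_N$ to each coset of $\Lambda$, and finitely many cosets carry all but an arbitrarily small part of the mass. Therefore
\begin{equation}\label{eq:limit}
\int\Theta\,d\nu_N\to\sum_{w+\Lambda\in\ZZ/\Lambda}\bar\nu(w+\Lambda)M_\Lambda(w)\quad\text{in }L^2(\mu).
\end{equation}
This proves Theorem~\ref{thm:A}, with any cell in place of the square.

For Corollary~\ref{cor:ue}, take $d=1$, so that $\Lambda=\ZZ$ by Lemma~\ref{lem:Lambda}. By Theorem~\ref{thm:D}(i), every weak$^*$ limit of the empirical measures is invariant under each $S_j$, so it equals $\mu$. \qed

\subsection{Proof of Theorem \ref{thm:B}}

We need to know that $\cA$ contains large parts of cosets.

\begin{lemma}\label{lem:monoid}
Let $(v_k)$ be a sequence in $\N^2$ with $P(v_k)\ne0$. There are $w_0\in\ZZ$ and a submonoid $\Sigma$ of $\ZZ$ containing $\Lambda$ such that $w_0+\Sigma\subset\cA$, and $W(v_k)\in w_0+(\Sigma-\Sigma)$ for infinitely many $k$.
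\end{lemma}

\begin{proof}
The monoid $\Sigma_0=\{h\in\ZZ:\cA+h\subset\cA\}$ contains $\Lambda$, and our $\Sigma$ will contain $\Sigma_0$. For $g\in\N$, the difference $W(gv)-W(v)$ does not depend on $v$, so it lies in $\Sigma_0$. We may therefore assume that each $v_k$ has coprime coordinates.

\emph{Large primes.} Let $e_{ij}\in\ZZ$ be the basis vector that corresponds to the class $\PP_i$ and the form $P_j$. Call $(i,j)$ \emph{free} if $\PP_i$ contains infinitely many primes that split completely in $K_j$. Let $M\in\N$ annihilate the images of all the $\rho_j$. We claim that $Me_{ij}\in\Sigma_0$ for every free pair.

To see this, use Lemma~\ref{lem:atoms} to write a coset in $\cA$ as $\beta^y(x)$ with $x\in X_y^+$. Take $p>y$ in $\PP_i$ that splits completely in $K_j$. Since $P$ has no repeated factor modulo $p$, there is $x_p\in\Z_p^2$ at which one $p$-adic component of $\xi_j$ has valuation $M$, while all other components of all the $\xi_{j'}$ are units. Then $\beta_p(x_p)=Me_{ij}$. For $y<p'<p$ choose $x_{p'}$ with $P(x_{p'})$ a unit, which is possible as $p'>\deg P$. Then $\beta_{p'}(x_{p'})=0$. The extended point lies in $X_p^+$ and has value $\beta^y(x)+Me_{ij}$, which proves the claim.

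Now fix $y\ge y_0$ so large that $(i,j)$ is free whenever $\PP_i$ contains a prime $p>y$ that splits completely in $K_j$. No inert prime $p>y$ divides $\xi_0(v_k)$, because $v_k$ has coprime coordinates. So $\beta_\infty(v_k)+\sum_{p>y}\beta_p(v_k)$ lies in the group generated by the free $e_{ij}$ and the images of the $\rho_j$. This group is finite modulo $\Sigma_0-\Sigma_0$. We pass to a subsequence on which the sum is constant modulo $\Sigma_0-\Sigma_0$.

\emph{Small primes.} For each $p\le y$ we find $\gamma_p\in\ZZ/\Lambda$ and a further subsequence such that
\begin{equation}\label{eq:small}
\beta_p(v_k)\text{ is constant modulo }\Z\gamma_p,\quad\text{and}\quad\beta_p(v_k)+n\gamma_p\text{ is a value of $\beta_p$ on $\Z_p^2$ for all }n\ge0 .
\end{equation}
We may assume that $v_k$ converges in $\Z_p^2$ to a point $x$, which is nonzero. If $P(x)\ne0$, then $\beta_p(v_k)$ is eventually constant and we take $\gamma_p=0$.

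Otherwise exactly one $p$-adic component of one $\xi_j$ vanishes at $x$, and this component is a linear form $\lambda\colon\Q_p^2\to\Q_p$. On a small ball $x+p^a\Z_p^2$, away from the zeros of $\lambda$, we have $\beta_p=\text{const}+\chi\circ\lambda$. Here $\chi\colon\Q_p^\times\to\ZZ/\Lambda$ is a homomorphism with $\chi(\Z_p^\times)$ finite. Put $\gamma_p=\chi(p)$. The first half of \eqref{eq:small} holds on a subsequence inside the ball. The second half holds because $\lambda$ maps the ball onto a $\Z_p$-module.

Let $v$ be a term of the final subsequence and $w_0=W(v)$. Let $\Sigma$ be generated by $\Sigma_0$ and lifts of the $\gamma_p$. By \eqref{eq:local}, $W(v_k)\in w_0+(\Sigma-\Sigma)$ along the subsequence. For large $y'$ we have $w_0+\Lambda=\beta^{y'}(v)$. By \eqref{eq:small}, altering the components of $v$ at the primes $p\le y$ adds any nonnegative combination of the $\gamma_p$ to this value. Lemma~\ref{lem:atoms} and the definition of $\Sigma_0$ give $w_0+\Sigma\subset\cA$.
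\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For (i)$\Rightarrow$(ii), let every $T_{i,r}$ be the rotation by $f(r)$ on the finite group, and let $A$ be a single point.

Assume (ii), and discard the linear forms that occur in no $R_i$. We use the notation of Section~\ref{sec:A} with $F_i=1_A$, and we put
\[
\theta(w)=\int_A\Theta(w)\,d\mu\ge0,\qquad m_\Delta(w)=\int_AM_\Delta(w)\,d\mu\ge0 .
\]
By \eqref{eq:limit} and Lemma~\ref{lem:atoms}, it is enough to find $w\in\cA$ with $m_\Lambda(w)>0$.

Let $\alpha=(\alpha_1,\dots,\alpha_\ell)$. Applying (ii) to $\Om\bmod k!$ gives $v_k\in\N^2$ with $P(v_k)\ne0$ and $\alpha(W(v_k))\in k!\,\Z^{d\ell}$. Take $w_0$ and $\Sigma$ from Lemma~\ref{lem:monoid}, and put $\Delta=\Sigma-\Sigma$. The coset $\alpha(w_0+\Delta)$ meets $k!\,\Z^{d\ell}$ for infinitely many $k$. Every subgroup of $\Z^{d\ell}$ is an intersection of subgroups of finite index, so $\alpha(w_*)=0$ for some $w_*\in w_0+\Delta$.

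By the multidimensional Szemer\'edi theorem \cite{FK} in its finitary form, there are $n_0\in\N$ and $c>0$, depending only on $\ell$ and $\mu(A)$, with the following property. For any commuting measure preserving maps $U_1,\dots,U_\ell$, there is $1\le n\le n_0$ with $\mu(A\cap\bigcap_iU_i^{-n}A)\ge c$. Since $\alpha(w_*+nh)=n\alpha(w_*+h)$, every $h\in\Delta$ has a multiple $nh$ with $1\le n\le n_0$ and $\theta(w_*+nh)\ge c$. These multiples have positive lower density in the centred boxes of the lattice $\Delta$. Therefore $m_\Delta(w_0)=m_\Delta(w_*)>0$.

Suppose that $m_\Lambda$ vanishes on $w_0+\Sigma$. The monoid $\Sigma$ contains a translate of every finite subset of $\Delta$, so it contains a F\o lner sequence $(\Delta_k)$ of $\Delta$. For each $k$ we can choose a finite set $\Lambda_k\subset\Lambda$ with
\[
\E_{h\in\Delta_k}\E_{h'\in\Lambda_k}\theta(w_0+h+h')<1/k .
\]
These double averages are asymptotically $\Delta$-invariant, so \eqref{eq:reiter} gives $m_\Delta(w_0)=0$. This is a contradiction. Hence $m_\Lambda(w)>0$ for some $w\in w_0+\Sigma\subset\cA$.
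\end{proof}

\subsection{Proof of Corollary \ref{cor:point}}

We verify (ii) of Theorem~\ref{thm:B}. As in the $Q$-trick of \cite{FKM}, we make $L$ divisible by a suitably chosen integer. After adding a form if necessary, $L=cP_1$ with $c\in\Q^\times$. Then $P_j(v_0)\ne0$ for $j\ne1$, and $P_1$ does not occur in the $R_i'$. Given $f$, partition the primes according to the value of $f(p)$, and let $M$ be the order of the target group.

Take $y\ge y_0$ so large that every class $\PP_i$ contains a prime $p\le y$, and no $P_j(v_0)$ with $j\ne1$ has a prime factor above $y$. If $x\in X_y$ is close enough to $v_0$ in every component, then for $j\ne1$ the $j$-th coordinate of $\beta^y(x)$ is $\Om(P_j(v_0))$. Choose such an $x_\infty$ in $(0,\infty)^2$ with $P_1(x_\infty)\ne0$.

Let $t$ be an integer with the sign of $P_1(x_\infty)$ that is composed of primes $p\le y$ and divisible by a high power of each of them. By adjusting the exponents we can arrange that $\Om(ct)\in M\Z^d$. For each $p\le y$ choose $x_p\in\Z_p^2$ close to $v_0$ with $P_1(x_p)=t$. The coordinate $j=1$ of $\beta^y(x)$ is then $\Om(t)$. By Lemma~\ref{lem:atoms}, the vector
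\[
w=\big(\Om(P_0(v_0)),\Om(t),\Om(P_2(v_0)),\dots,\Om(P_s(v_0))\big)
\]
satisfies $\bar\nu(w+\Lambda)>0$. Moreover $\alpha_i(w)=k_i\Om(ct)\in M\Z^d$ for every $i$.

By Theorem~\ref{thm:D}(i), the finitely many cosets of $M\Lambda$ in $w+\Lambda$ receive asymptotically equal mass. So some $v\in\N^2$ with $P(v)\ne0$ has $W(v)\in w+M\Lambda$. Then $\Om(R_i(v))\in M\Z^d$, and $|R_i(v)|$ lies in the kernel of $f$ for every $i$. \qed

\subsection{Proof of Theorem \ref{thm:C}}

(i) Write $T_r=S^{\Om(r)}$. Apply Theorem~\ref{thm:D} to a triangle $U$ and to the forms $m^2+n^2$, $m$, $n$, $m+n$, $m-n$. The form $m$ occurs only in the iterate of $F$. By asymptotic invariance in that coordinate, replacing $F$ by $\E_{h\in\Lambda_k}S^hF$ changes the average by $o(1)$ in $L^2(\mu)$, for any fixed finite set $\Lambda_k\subset\Lambda_\Q$. Let $(\Lambda_k)$ be a F\o lner sequence. By the mean ergodic theorem, it suffices to show that the projection of $F$ onto the $\Lambda_\Q$-invariant functions is zero.

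The squared norm of this projection is the spectral mass of the set of functions $\zeta\circ\Om$, where $\zeta$ is a character of $\Z^d/\Lambda_\Q$. By \eqref{eq:congr}, $\zeta(\Om(p))=\zeta(\rho([p]))$ outside a convergent set of primes. The right side is a Dirichlet character, so $\zeta\circ\Om$ is pretentious. Hence the mass is zero if $F$ is orthogonal to the pretentious factor. If $G$ has this property instead, use the form $m+n$.

(ii) By symmetry we may assume that $c=a$ or $c=a+b$. We use the parametrizations from \cite{AM}, which are respectively
\begin{align*}
(x,y,z)&=\big(m^2-bn^2,\ 2\sqrt a\,mn,\ m^2+bn^2\big),\\
(x,y,z)&=\big(m^2-2bmn-abn^2,\ m^2+2amn-abn^2,\ m^2+abn^2\big).
\end{align*}
In both cases $x$ and $y$ have square discriminant, so the family is admissible. Corollary~\ref{cor:point} applies with $v_0=(1,0)$ and $L=2\sqrt a\,n$. The intersection therefore has positive measure for a set of $(m,n)$ of positive lower density. Outside a set of density zero, $|x|$, $|y|$ and $|z|$ are nonzero and distinct. \qed

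\section{Open questions}\label{sec:questions}

Finite generation is what bounds the number of possible contributions of the large primes in Lemma~\ref{lem:sieve}. For general actions, the clauses of \cite[Conjectures 1 and 2]{Fr} on rational functions of degree zero will need another idea. Two other questions are suggested by the proof.

\begin{question}
Does the analogue of Theorem~\ref{thm:D} hold for three irreducible quadratic forms?
\end{question}

This is the case that arises from the equation $x^2+y^2=2z^2$. Our hypergraph has few vertices because the quadratic form is preserved, up to a constant, by multiplication by $\pi$. Non-proportional quadratic forms share no such family of symmetries.

\begin{question}
When $d=1$, is the sum in Theorem~\ref{thm:D}(i) of order $(\log\log N)^{-1/2}$, as it would be for independent Poisson variables of mean $\log\log N$?
\end{question}

\appendix

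\section{Some estimates}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Start with the trivial partition of each factor $\Z^d$. Let $\Phi'$ be the conditional expectation of $\Phi$ with respect to the product partition, defined to be $0$ on null atoms. If the conclusion fails, then by multilinearity it fails for a product of $\pm1$-valued functions. Refining the partitions by their level sets increases $\|\Phi'\|_{L^2(\tau)}^2$ by at least $\eta^2$. The process stops after at most $\eta^{-2}$ steps. The resulting $\Phi'$ is a sum of one product function for each atom.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Let $I'\subset I$ be nonempty, pick $i\in I'$, and condition on the variables outside $e_i$. Every other $\Psi_{i'}$ then depends on at most one variable. Hence $|\mathbb E(\prod_{i'\in I'}\Psi_{i'})|\le2^{-|I|}$. Expanding the product, we get
\[
\mathbb E\Big(\prod_{i\in I}\big(1+\tfrac\delta2\Psi_i\big)\Big)\le2 .
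\]
The product is nonnegative. Since $1+t\ge e^{t-t^2}$ for $|t|\le1/2$, it is at least $e^{\delta^2|I|/4}$ when $\E_{i\in I}\Psi_i\ge\delta$. Apply Markov's inequality, and repeat the argument for the functions $-\Psi_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Implied constants may depend on everything except $N$, $\cB$ and the primes and patterns that vary below. The polynomial $F=F_1\cdots F_V$ is squarefree over $\Q$ and has degree at most $2V$. For large $p$, the density $g(p)$ of its zeros modulo $p$ is at most $2V/p$, and it has $O(1)$ singular zeros modulo $p$. So the density of the $v$ with $p^2\mid F(v)$ is $O(p^{-2})$.

Put $S_p(v)=\{x:p\mid F_x(v)\}$. Let $\mu_p$ be the distribution of $S_p(v)$ when $v$ is uniform modulo $p$. Let $\mu_p'$ be the distribution under which the events $x\in S_p$ have the same probabilities but are independent. Both measures give mass $O(p^{-2})$ to the sets of size at least two, so $\|\mu_p-\mu_p'\|_1=O(p^{-2})$. Choose $z\ge\max(q,4V)$ so large that these statements hold for $p>z$, and that each of the two $O(p^{-2})$ quantities has sum at most $\eps/10$ over $p>z$. Put
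\[
w=\lceil600V/\eps\rceil,\qquad y=N^{1/w},\qquad Z=N^{1/20}.
\]

A \emph{pattern} is a family $S=(S_p)_{z<p\le y}$ of subsets of $\{1,\dots,V\}$. We write
\[
D(S)=\prod_{p:\,S_p\ne\emptyset}p,\qquad Y^*(S)=\Big(\sum_{p:\,x\in S_p}\Om(p)\Big)_{x\le V}.
\]
Let $\mu=\bigotimes_p\mu_p$ and $\mu'=\bigotimes_p\mu_p'$, so that $\|\mu-\mu'\|_1\le\eps/10$. Define $\sigma_N$ to be the distribution of $Y^*$ under $\mu'$. It is a product measure.

\emph{Primes up to $z$.} The zero set of $F$ in $\Z_p^2$ is null. So for large $k$, the $v$ such that $p^k\mid F(v)$ for some $p\le z$ have relative density at most $\eps/10$ in the cell. Split $C$ into cells of modulus $q'=q\prod_{p\le z}p^k$, and discard those that consist of such $v$. On a remaining cell $C'$, the primes $p\le z$ contribute a constant vector $t_{C'}$ to $Y(v)$. From now on $v$ is uniform in $C_N'$. Since $U$ is a rectangle, for $D$ coprime to $q'$ the probability of any set of residue classes modulo $D$ is its density plus $O(D/N)$.

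\emph{Primes between $z$ and $y$.} Let $S(v)$ be the pattern of $v$. By Mertens' estimate, the mean of $\log D(S(v))$ is at most $3V\log y$ for large $N$. The same is true of $\log D(S)$ under $\mu$. Markov's inequality gives
\begin{equation}\label{eq:markov}
\Pr\big(D(S(v))>Z\big)\le\eps/10\qquad\text{and}\qquad\mu\big(D(S)>Z\big)\le\eps/10 .
\end{equation}

Fix a pattern $S$ with $D=D(S)\le Z$, and put $X=\prod_{p\mid D}\mu_p(S_p)$. Let $e$ run over the squarefree products of primes in $(z,y]$ that do not divide $D$. Then
\[
\Pr\big(S_p(v)=S_p\text{ for all }p\mid D,\text{ and }e\mid F(v)\big)=X\prod_{p\mid e}g(p)+O(De/N).
\]
Selberg's upper bound sieve \cite[Theorem 3.2]{HR} gives
\[
\Pr(S(v)=S)\le\frac XG+O\Big(\sum_{e\le Z^2}3^{\omega(e)}\frac{De}N\Big),\qquad G=\sum_{e\le Z}\prod_{p\mid e}\frac{g(p)}{1-g(p)},
\]
where $\omega(e)$ is the number of prime factors of $e$. The error term is $O(N^{-1/2})$. The number $G\prod_{z<p\le y,\,p\nmid D}(1-g(p))$ is the $\mu$-probability that the primes $p\nmid D$ carrying a nonempty set have product at most $Z$. By \eqref{eq:markov} it is at least $1/2$. Hence
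\begin{equation}\label{eq:dominate}
\Pr(S(v)=S)\le2\mu(S)+O(N^{-1/2}).
\end{equation}
The number of patterns with $D(S)\le Z$ is at most $\sum_{D\le Z}2^{V\omega(D)}=O(N^{1/10})$, so these errors sum to $o(1)$.

\emph{Primes above $y$.} Outside an event of probability $\eps/10+o(1)$, we have $F(v)\ne0$ and $p^2\nmid F(v)$ for all $z<p\le y$. As $|F_x(v)|\le N^3$ for large $N$, each $F_x(v)$ then has at most $3w$ prime factors above $y$. So
\[
Y(v)\in t_{C'}+Y^*(S(v))+\mathcal T_0,\qquad\mathcal T_0=\{0,1,\dots,3w\}^{dV}.
\]
Let $\mathcal T$ be the union of the sets $t_{C'}+\mathcal T_0$. By \eqref{eq:markov} and \eqref{eq:dominate},
\begin{align*}
\Pr_{v\in C_N'}\big(Y(v)\in\cB\big)&\le\frac{2\eps}{10}+2\mu\big(Y^*\in\cB-t_{C'}-\mathcal T_0\big)+o(1)\\
&\le\frac{4\eps}{10}+2|\mathcal T_0|\max_{t\in\mathcal T}\sigma_N(\cB-t)+o(1).
\end{align*}
Average over the cells $C'$, add $\eps/10+o(1)$ for the discarded ones, and use $2|\mathcal T_0|\le(4000V/\eps)^{dV}$.
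\end{proof}

\end{document}
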